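\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the noise-induced escape from an unstable invariant set:\\
Pressure and cycling beyond hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
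\noindent
A diffusion with small noise intensity $\sigma$ leaves a neighbourhood of an
invariant set at a rate given by a principal Dirichlet eigenvalue. For
hyperbolic sets, Kifer showed that this eigenvalue converges to a topological
pressure. We study what remains of this result for an arbitrary smooth drift.
The pressure is always a lower bound, and it is the limit for a large class of
non-hyperbolic sets. In general there is no limit: we give a polynomial vector
field with additive noise whose escape rate is asymptotically a non-constant
periodic function of $\log|\log\sigma|$. A monotonicity formula, valid for every
smooth drift on a torus with additive noise, excludes any faster oscillation.
The same mechanism yields a polynomial hypoelliptic diffusion violating
Arrhenius' law. Its mean exit time is of order at most $\sigma^{-2}$ along one
sequence $\sigma\to0$, and at least $\e^{c/\sigma^2}$ along another.
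\end{abstract}

{\small 2020 {\it Mathematical Subject Classification.\/} 60H10, 37D35
(primary), 35P15, 37D30, 60F10 (secondary).}\\
{\small{\it Keywords and phrases.\/} Stochastic exit problem, principal
eigenvalue, escape rate, topological pressure, dominated splitting, cycling,
Arrhenius' law.}

\section{Introduction}

Solutions of a differential equation perturbed by noise of small intensity
$\sigma$ eventually leave a given bounded set $\cD$. Two numbers summarise how
long this takes. If $\cD$ contains an attractor, the mean exit time is
exponentially large in $1/\sigma^2$, and one looks for the exponent. This is
Arrhenius' law, which holds for elliptic noise when the deterministic system
has finitely many equivalence classes~\cite[Chapter~6]{FW}. If $\cD$ contains
only unstable invariant sets, the survival probability typically decays at a
rate of order one, given by the principal Dirichlet eigenvalue of the generator.

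Both numbers enter the theory of \emph{cycling}. Day~\cite{Day} found that the
law of the exit point on an unstable periodic orbit has no limit as
$\sigma\to0$, but turns around the orbit by an angle proportional to
$|\log\sigma|$. Berglund and Gentz~\cite{BG} identified the rotating profile as
a periodicised Gumbel law. Its exponential tail comes from the small-noise limit
of a principal eigenvalue near the orbit. Among the problems they leave open are
a better understanding of the spectrum and the treatment of more general
geometries. When the orbit is replaced by an arbitrary invariant set, the first
thing one needs to know is whether the principal eigenvalue still has a limit,
and what that limit is.

This question goes back to the 1970s~\cite{DEF}. Kifer answered it for
hyperbolic equilibria and periodic orbits~\cite{Kifer80}, and then for
uniformly hyperbolic sets, where the limit is a topological
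pressure~\cite{Kifer90}. Invariant boundaries are treated in~\cite{EK},
gradient drifts in~\cite{CL}, and randomly perturbed hyperbolic maps
in~\cite{BCL}. Recent work concerns degenerate drifts on the
circle~\cite{Koresski}, and the effect of the regularity of a gradient drift on
convergence~\cite{Zhang}. To our knowledge, it was not known whether the limit
exists for every smooth drift, or even for every polynomial one.

We show that it does not, and we describe what holds instead. Without any
hyperbolicity, the eigenvalue lies asymptotically between two pressures, which
coincide for many non-hyperbolic systems (Theorem~\ref{thm_pressure} and
Corollary~\ref{cor_limit}). For additive noise on a torus, it can oscillate at
most on the scale $\log|\log\sigma|$ (Theorem~\ref{thm_slow}). For an explicit
polynomial system it does oscillate on this scale, with a periodic profile
(Theorem~\ref{thm_cycling}). Thus cycling can affect the escape rate itself. It
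can even affect the Arrhenius exponent, once one coordinate receives the noise
only through the others (Theorem~\ref{thm_arrhenius}).

Section~\ref{sec_res} contains the setting, two heuristic arguments, the
results and a discussion. The two pressure bounds are proved in
Sections~\ref{sec_low} and~\ref{sec_up}, and the monotonicity formula in
Section~\ref{sec_slow}. Section~\ref{sec_sp} provides sample-path estimates for
the polynomial system, from which Section~\ref{sec_exit} deduces the last two
theorems.

\section{Results}
\label{sec_res}

\subsection{Stochastic differential equations with an invariant set}

Consider the equation
\begin{equation}
\label{sde}
\dd z_t=f(z_t)\,\dd t+\sigma g(z_t)\,\dd W_t
\end{equation}
in $\R^d$, and let $\tau$ be the first-exit time from a bounded open set $\cD$.
We also allow $\cD=\T^d$, in which case $\tau=\infty$. We assume that $f$ and
$g$ are smooth and that $gg^{\rm T}$ is positive definite on $\overline\cD$.
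After a modification away from $\overline\cD$, both are bounded with all their
derivatives, and $gg^{\rm T}$ is uniformly elliptic. For a bounded continuous
function $V$ we set
\begin{equation}
\label{lambda}
\lambda_\sigma(V)=\lim_{t\to\infty}\frac1t\log\sup_{z\in\cD}
\E^z\Bigl[\e^{\int_0^tV(z_s)\dd s}1_{\{\tau>t\}}\Bigr]\;.
\end{equation}
By submultiplicativity, the limit is also the infimum over $t>0$. For regular
data, $\lambda_\sigma(V)$ is the principal Dirichlet eigenvalue of the generator
plus $V$. The \emph{escape rate} is $-\lambda_\sigma(0)$. Throughout the paper,
\[
L=|\log\sigma|\;,
\]
and $c,C$ denote positive constants independent of $\sigma$.

Let $\phi_t$ be the flow of $f$, and put $F=\phi_1$ and
$\bar V=\int_0^1V\circ\phi_t\,\dd t$. Let $\Lambda$ be the set of points whose
full orbit lies in $\overline\cD$. We assume that $\Lambda$ is non-empty and
contained in $\cD$. For an ergodic $F$-invariant measure $\mu$ on $\Lambda$,
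write $h(\mu)$ for its entropy and $\chi^+(\mu)$ for the sum of its positive
Lyapunov exponents. Define
\begin{equation}
\label{pressure}
\cP(V)=\sup_\mu\Bigl\{h(\mu)-\chi^+(\mu)+\int\bar V\,\dd\mu\Bigr\}\;.
\end{equation}

For a continuous function $\varphi$ on a compact $F$-invariant set $\cC$, write
$\varphi^{(n)}=\sum_{k<n}\varphi\circ F^k$. The variational
principle~\cite[Chapter~9]{Walters} states that
\begin{equation}
\label{vp}
P(\cC,\varphi):=\sup_{\rho>0}\limsup_{n\to\infty}\frac1n\log\sup_S
\sum_{y\in S}\e^{\varphi^{(n)}(y)}
=\sup_\mu\Bigl\{h(\mu)+\int\varphi\,\dd\mu\Bigr\}\;.
\end{equation}
Here $S$ runs over the $(n,\rho)$-separated subsets of $\cC$, and $\mu$ over
the ergodic measures on $\cC$.

A \emph{$\delta$-chain} is a finite sequence with $|z_{k+1}-F(z_k)|\le\delta$.
Two points belong to the same \emph{chain class} if, for every $\delta>0$, some
periodic $\delta$-chain in $\Lambda$ contains both. Chain classes are compact
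and $F$-invariant. A continuous $DF$-invariant splitting
$\R^d=E_1\oplus\dots\oplus E_\ell$ over a class $\cC$ is \emph{dominated} if
there is an $N$ such that
\[
|DF^Nu|\le\tfrac12|DF^Nv|
\]
for every $j$ and all unit vectors $u\in E_1\oplus\dots\oplus E_j$ and
$v\in G_j:=E_{j+1}\oplus\dots\oplus E_\ell$ at the same point~\cite{BDV}. The
trivial splitting $\ell=1$ is always available. We put $G_0=\R^d$,
$G_\ell=\{0\}$, $J_j=\log|\det DF|_{G_j}|$ with $J_\ell=0$, and
\[
p_\cC(\theta)=P\Bigl(\cC,\bar V-\sum_{j=0}^\ell\theta_jJ_j\Bigr)\;,
\qquad\theta\in\R^{\ell+1}\;.
\]
Finally, $\Delta$ is the simplex $\{\theta_j\ge0,\ \sum_j\theta_j=1\}$.

\subsection{Heuristics 1: Tubes and entropy}

Suppose we ask a sample path to stay within distance of order $\sigma$ of a
given orbit. The noise must then counteract every expanding direction, which has
probability about $\e^{-\chi^+t}$. Neutral directions cost nothing on the
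exponential scale. There are about $\e^{ht}$ distinguishable orbits to choose
from, which suggests~\eqref{pressure}.

This strategy is available for every vector field, so it gives a lower bound.
It is optimal if noisy paths cannot avoid the expansion felt by true orbits.
A dominated splitting prevents them from doing so.

\subsection{Heuristics 2: Loops closed by the noise}

Now take an attracting figure-eight, made of two homoclinic loops of a saddle
with eigenvalues $\pm1$. The only invariant probability measure sits at the
saddle and has $\chi^+=1$. Yet noisy paths pay nothing to stay near the
figure-eight. They run through one loop after another, and each loop takes a
time close to $L$.

Let each loop restart an oscillator whose phase, a time $t$ later, is $\log t$.
Its average over a loop is then
\[
\frac1L\int_0^L\e^{\ii\log t}\,\dd t=\frac{\e^{\ii\log L}}{1+\ii}\;,
\]
which is periodic in $\log L$. To change this average, a path has to linger at
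the saddle, at a cost proportional to the delay. A small potential cannot pay
for that.

The following polynomial system realises this picture. Its variables are
$\xi=(x,y,r,w)\in\R^3\times\mathbb C$. With
$H=\frac12y^2-\frac12x^2+\frac14x^4$, it reads
\begin{equation}
\label{sys}
\begin{aligned}
\dot x&=y\;, &\dot r&=\kappa x^2-r^3\;,\\
\dot y&=x-x^3-yH\;,\qquad
&\dot w&=\bigl[2\ii r^2+\kappa(1-|w|^2)\bigr]w+x^2(1-w)\;.
\end{aligned}
\end{equation}
The figure-eight is $\{H=0\}$. Between two excursions from the saddle we have
$2r^2\simeq1/t$, so that the argument of $w$ grows like $\log t$. We shall use
the sets
\[
\cD_0=\{|H|<h_0,\ |r|<3,\ |w|<2\}\;,\qquad
\cK=\{|H|\le\tfrac12h_0,\ |r|\le2,\ |w|\le\tfrac32\}\;.
\]

\subsection{Main results: Pressure and cycling}

\begin{theorem}[Pressure bounds]
\label{thm_pressure}
Choose any dominated splitting, possibly trivial, over each chain class $\cC$.
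Then
\[
\cP(V)\le\liminf_{\sigma\to0}\lambda_\sigma(V)
\le\limsup_{\sigma\to0}\lambda_\sigma(V)
\le\sup_\cC\min_{\theta\in\Delta}p_\cC(\theta)\;.
\]
\end{theorem}

\begin{cor}
\label{cor_limit}
Assume that each chain class $\cC$ has a dominated splitting with one of the
following properties.
\begin{enumerate}
\item[\rm(a)] For some $j$, every ergodic measure on $\cC$ has non-positive
exponents on $E_1\oplus\dots\oplus E_j$ and non-negative exponents on $G_j$.
\item[\rm(b)] No ergodic measure on $\cC$ has both a positive and a negative
exponent in the same bundle $E_i$, and $p_\cC$ is differentiable at one of its
minimisers on $\Delta$.
\end{enumerate}
Then $\lambda_\sigma(V)\to\cP(V)$ as $\sigma\to0$, whatever the coefficient $g$.
\end{cor}

The next result assumes nothing about the dynamics.

\begin{theorem}[Monotonicity]
\label{thm_slow}
Let $\cD=\T^d$, let $g$ be the identity matrix, and let $f$ and $V$ be smooth.
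There is a constant $C$ such that, for all sufficiently small $\sigma$,
\[
\frac{\dd}{\dd L}\lambda_\sigma(V)\le\frac CL\;.
\]
Thus $\lambda_\sigma(V)-C\log|\log\sigma|$ does not increase as $\sigma$
decreases.
\end{theorem}

Suppose that $\lambda_\sigma(V)=q(\vartheta(L))+o(1)$, with $q$ continuous,
periodic and non-constant, and $\vartheta$ continuous, increasing and unbounded.
In each period, $\lambda_\sigma(V)$ has to rise by a fixed amount, so the
theorem forces $\vartheta(L)=O(\log L)$. In particular, cycling in
$|\log\sigma|$ is impossible for the eigenvalue. Cycling in $\log|\log\sigma|$
does occur.

\begin{theorem}[Cycling of the escape rate]
\label{thm_cycling}
There exist rational numbers $\kappa,h_0,\nu>0$ and a continuous
$2\pi$-periodic function $Q$, with range $[-1/\sqrt2,1/\sqrt2]$, such that the
following holds. Complete~\eqref{sys} by the equation
\[
\dot\zeta=\nu(3+\re w)\zeta\;,
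\]
and add independent noise terms $\sigma\,\dd W$ to all six real coordinates. Let
$\cD=\cD_0\times\{|\zeta|<1\}$. Then $\Lambda\subset\cD$, and the escape rate
satisfies
\[
-\lambda_\sigma(0)=\nu\bigl[3+Q(\log|\log\sigma|)\bigr]+o(1)
\qquad\text{as }\sigma\to0\;.
\]
\end{theorem}

Remark~\ref{rem_torus} transfers this example to a torus, so the scale in
Theorem~\ref{thm_slow} is optimal.

\begin{theorem}[Failure of Arrhenius' law]
\label{thm_arrhenius}
With the same $\kappa$, $h_0$ and $Q$, complete~\eqref{sys} by the equations
\[
\dot Z=-Z\;,\qquad\dot Y=Z^2(\re w-Y)\;,
\]
and add independent noise terms $\sigma\,\dd W$ to all real coordinates except
$Y$. This diffusion in $\R^7$ satisfies H\"ormander's bracket condition
everywhere. Start it with $\xi_0\in\cK$, $Z_0=0$, $Y_0=-1$, and let $\tau$ be its
first-exit time from $\cD_0\times\{|Z|<1,\ -3<Y<0\}$. There are $c,C>0$ such
that, for all sufficiently small $\sigma$,
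\begin{align*}
\E[\tau]&\le C\sigma^{-2}
&&\text{if }Q(\log|\log\sigma|)\ge\tfrac12\;,\\
\Prob\{\tau\le\e^{c/\sigma^2}\}&\le\e^{-c/\sigma^2}
&&\text{if }Q(\log|\log\sigma|)\le-\tfrac12\;.
\end{align*}
In particular, $\sigma^2\log\E[\tau]$ has no limit as $\sigma\to0$.
\end{theorem}

\subsection{Discussion}

\begin{itemize}
\item {\bf Range of Corollary~\ref{cor_limit}:} Condition (a) covers hyperbolic
classes, which is Kifer's case. It also covers any class reduced to one
equilibrium or one periodic orbit, however degenerate, any class on which all
exponents vanish, and any partially hyperbolic class with vanishing central
exponents, such as a compact group extension of a hyperbolic set. The first half
of (b) holds when the central bundles are one-dimensional, and it allows central
exponents to change sign from one measure to another. The number of classes may
be infinite.

\item {\bf The periodic orbit:} For a planar unstable orbit with Lyapunov
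exponent $\lambda_+$ we recover the escape rate $\lambda_+$. The rate
$2\lambda_+$ in~\cite[Section~6.1]{BG} is that of the process killed on the
orbit itself. We do not treat invariant boundaries here.

\item {\bf Origin of the methods:} Combining volume estimates with separated
sets is the approach of~\cite{BR,Young,Kifer90}. Deterministic lower bounds of
the form~\eqref{pressure} appear in~\cite{Young,DWY}, and domination replaces
hyperbolicity in related problems in~\cite{CY,CCE}. Theorem~\ref{thm_slow} is in
the spirit of the Li--Yau inequality~\cite{LY}, and its proof uses Malliavin's
integration by parts. Logarithmic passage times near saddles are
classical~\cite{SH,Bakhtin}, as are oscillating time averages~\cite{Gaun} and
abnormal deterministic escape rates near saddle connections~\cite{BBS}.

\item {\bf Limitations:} We do not characterise all vector fields for which
$\lambda_\sigma(V)$ converges. Theorem~\ref{thm_slow} is proved only for
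additive noise and without boundary. The polynomial examples are not generic,
since they have homoclinic loops and a continuum of equilibria. The noise is
elliptic in Theorem~\ref{thm_cycling}, but only hypoelliptic in
Theorem~\ref{thm_arrhenius}. Whether Arrhenius' law can fail for a polynomial
drift with elliptic noise is not settled here.
\end{itemize}

\section{The lower bound}
\label{sec_low}

For a matrix $M$, let $\|\wedge M\|=\max_{0\le k\le d}\|\wedge^kM\|$. This
quantity is submultiplicative and at least $1$. Put
$\psi_N=\frac1N\log\|\wedge DF^N\|$. By the multiplicative ergodic theorem,
$\int\psi_N\,\dd\mu\to\chi^+(\mu)$ for every ergodic $\mu$. Cutting an orbit
into blocks of length $N$, and averaging over the $N$ possible offsets, gives
\begin{equation}
\label{subadd}
\log\|\wedge DF^n(y)\|\le\psi_N^{(n)}(y)+C_N
\qquad\text{for all }y\in\Lambda,\ n\ge0\;.
\end{equation}

\begin{lemma}[Cost of following an orbit]
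\label{lem_tube}
Given $N\ge1$ and $\eta,\rho>0$, there are an integer $T$ and $\sigma_0>0$ such
that
\[
\Prob^z\Bigl\{|z_T-\phi_T(y)|\le\sigma,\
\sup_{t\le T}|z_t-\phi_t(y)|\le\rho\Bigr\}\ge\e^{-\psi_N^{(T)}(y)-\eta T}
\]
whenever $\sigma<\sigma_0$, $y\in\Lambda$ and $|z-y|\le\sigma$.
\end{lemma}

\begin{proof}
Let $U(t,s)$ be the principal solution of the linearisation along $\phi_t(y)$,
and put $e=(z-y)/\sigma$. Fix $T$. By Gronwall's inequality,
$(z_T-\phi_T(y))/\sigma$ is within $O(\sigma)$ in $L^2$ of a Gaussian vector with
mean $U(T,0)e$ and covariance
\[
\Sigma=\int_0^TU(T,s)\,gg^{\rm T}(\phi_s(y))\,U(T,s)^{\rm T}\,\dd s\;.
\]
The probability of leaving the tube of radius $\rho$ tends to $0$. Both
statements are uniform in $y$ and $e$.

By ellipticity, $cS\le\Sigma\le CS$ with constants independent of $T$, where
\[
S=\sum_{k=0}^TU(T,k)U(T,k)^{\rm T}\;.
\]
Since $S\ge I$ and $S\ge U(T,0)U(T,0)^{\rm T}$, we have
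$(v-U(T,0)e)^{\rm T}S^{-1}(v-U(T,0)e)\le4$ for $|v|\le1$. Hence the Gaussian
vector lies in the unit ball with probability at least $c(\det S)^{-1/2}$.

By the Cauchy--Binet formula, $\det S$ is a sum of at most $(d(T+1))^d$ terms
of the form
\[
\bigl|U(T,k_1)e_{i_1}\wedge\dots\wedge U(T,k_d)e_{i_d}\bigr|^2\;,
\qquad k_1\le\dots\le k_d\le k_{d+1}:=T\;,
\]
where the $e_i$ are the basis vectors. We build this wedge product by
transporting the first $j$ factors from time $k_j$ to time $k_{j+1}$, and then
appending the next factor. Its norm is therefore at most
\[
\prod_{j=1}^d\|\wedge^jU(k_{j+1},k_j)\|\le\e^{\psi_N^{(T)}(y)+dC_N}\;,
\]
by~\eqref{subadd} and because $\psi_N\ge0$. So the Gaussian probability is at
least $c_NT^{-d/2}\e^{-\psi_N^{(T)}(y)}$.

Choose $T$ with $c_NT^{-d/2}\ge2\e^{-\eta T}$, and then let $\sigma\to0$. The
Gaussian densities are uniformly bounded, so the $L^2$ approximation implies
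uniform convergence of the probabilities of the unit ball.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm_pressure}]
Fix $N$ and $\eta$, and let $\varphi=\bar V-\psi_N$. Choose
$\rho<\operatorname{dist}(\Lambda,\partial\cD)$ so small that $V$ varies by at
most $\eta$ over distance $\rho$ near $\Lambda$, and that the upper limit
in~\eqref{vp} at scale $3\rho$ exceeds $P(\Lambda,\varphi)-\eta$. Take $T$ and
$\sigma<\sigma_0$ from Lemma~\ref{lem_tube}. Choose finitely many points
$z^i\in\Lambda$ such that the balls of radius $\sigma$ around them cover
$\Lambda$.

Let $n$ be a multiple of $T$, and let $S\subset\Lambda$ be
$(n,3\rho)$-separated. For $y\in S$, start the process at a point $z^i$ within
distance $\sigma$ of $y$. By the Markov property, it stays $\rho$-close to
$\phi_t(y)$ up to time $n$ with probability at least
$\e^{-\psi_N^{(n)}(y)-\eta n}$. These events are disjoint for different $y$, and
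they imply $\tau>n$. Therefore
\[
\sum_i\E^{z^i}\Bigl[\e^{\int_0^nV(z_s)\dd s}1_{\{\tau>n\}}\Bigr]
\ge\e^{-2\eta n}\sum_{y\in S}\e^{\varphi^{(n)}(y)}\;.
\]
The number of points $z^i$ does not depend on $n$. Restricting $n$ to multiples
of $T$ does not change the upper limit in~\eqref{vp}, since a separated set stays
separated when $n$ increases. Thus
$\lambda_\sigma(V)\ge P(\Lambda,\varphi)-3\eta$. Letting $\eta\to0$, we get
\[
\liminf_{\sigma\to0}\lambda_\sigma(V)\ge h(\mu)+\int(\bar V-\psi_N)\,\dd\mu
\]
for every ergodic $\mu$. It remains to let $N\to\infty$.
\end{proof}

\section{The upper bound}
\label{sec_up}

\subsection{A volume estimate}

Fix a large ball $B$ containing a neighbourhood of $\overline\cD$. On the torus,
take $B=\T^d$.

\begin{lemma}
\label{lem_volume}
Let $\cC$ be a chain class with a dominated splitting, and let
$\theta\in\Delta$ and $\eta>0$. There exist an open neighbourhood $U$ of $\cC$
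and $\delta,C>0$ with the following property. If $\|F_k-F\|_{C^1(B)}\le\delta$
for all $k$, and $z_{k+1}=F_k(z_k)$, then for all $n\ge1$,
\[
\int1_{\{z_0,\dots,z_{n-1}\in U\}}\,\e^{\sum_{k<n}\bar V(z_k)}\,\dd z_0
\le C\e^{n(p_\cC(\theta)+3\eta)}\;.
\]
\end{lemma}

\begin{proof}
Let $N$ be as in the definition of domination. For $z\in\cC$ and $j<\ell$,
consider the cone
\[
K_j(z)=\{u+v:\ u\in E_1\oplus\dots\oplus E_j,\ v\in G_j,\ |u|\le a|v|\}\;.
\]
The map $DF^N$ sends it into the cone of aperture $a/2$ at $F^N(z)$. By uniform
continuity, we can choose $a$ and then $\rho_0$ so small that the following
holds. Let $z,z'\in\cC$ with $|F^N(z)-z'|\le\rho_0$, and let
$\|M-DF^N(z)\|\le\rho_0$. Then $M$ is invertible, $MK_j(z)\subset K_j(z')$, and
\begin{equation}
\label{jac}
\log|\det M|_\Pi|\ge J_j^{(N)}(z)-\eta
\end{equation}
for every subspace $\Pi\subset K_j(z)$ of the same dimension as $G_j$.

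Next take $\rho$ and $\delta$ so small that $\bar V$ varies by at most $\eta$
over distance $2\rho$ near $\cC$, and that the following holds on the ball of
radius $2\rho$ around any $z\in\cC$. Every composition of $N$ maps $F_k$ has
derivative within $\rho_0$ of $DF^N(z)$, and values within $\rho_0-2\rho$ of
$F^N(z)$.

Put $\varphi=\bar V-\sum_j\theta_jJ_j$. By~\eqref{vp}, there are a multiple $m$
of $N$ and a maximal $(m,\rho)$-separated set $S\subset\cC$ such that
\begin{equation}
\label{sumS}
\sum_{y\in S}\e^{\varphi^{(m)}(y)}\le\e^{m(p_\cC(\theta)+\eta)}\;.
\end{equation}
Finally, shrink $U$ and $\delta$ so that every segment $z_k,\dots,z_{k+m-1}$
with $z_k\in U$ stays $2\rho$-close to the orbit of some point of $S$.

We may assume that $m$ divides $n$. Concatenating $n/m$ orbit segments of
length $m$ starting in $S$ gives a sequence $x_0,\dots,x_{n-1}$. The domain of
integration is covered by the corresponding sets
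\[
A=\{z_0:\ |z_k-x_k|\le2\rho\text{ for all }k<n\}\;.
\]
If $A\ne\emptyset$, then $|F^N(x_k)-x_{k+N}|\le\rho_0$ for all $k<n-N$.

Fix $j<\ell$ and slice $A$ by affine subspaces parallel to $G_j(x_0)$. Let
$z_0\ne z_0'$ lie in the same slice. Write $z_{k+N}-z'_{k+N}=M(z_k-z_k')$, where
$M$ is the average of the derivative along a line segment. By induction,
$z_k-z'_k$ is a non-zero element of $K_j(x_k)$ for all multiples $k<n$ of $N$.

So the map sending $z_0$ to the component of $z_{n-N}-x_{n-N}$ in
$G_j(x_{n-N})$ is injective on the slice, and its image is bounded uniformly in
$n$. By~\eqref{jac}, its Jacobian is at least
$c\exp\{\sum_{k<n}J_j(x_k)-\eta n\}$. The change-of-variables formula and
Fubini's theorem give
\[
\operatorname{Leb}(A)\le C\exp\Bigl\{-\sum_{k<n}J_j(x_k)+\eta n\Bigr\}\;.
\]
This is trivially true for $j=\ell$ as well. We take the geometric mean of these
bounds with weights $\theta_j$. The contribution of $A$ to the integral is then
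at most $C\exp\{\sum_{k<n}\varphi(x_k)+2\eta n\}$. Summing over all sequences
with the help of~\eqref{sumS} proves the lemma.
\end{proof}

\subsection{Reduction to the chain classes}

Call a $\delta$-chain in $\overline\cD$ \emph{admissible} if $\phi_t(z_k)$ is
within $\delta$ of $\overline\cD$ for all $k$ and all $t\in[0,1]$.

\begin{lemma}
\label{lem_blocks}
Let an open neighbourhood $U_\cC$ of each chain class be given. There exist
finitely many of them, $U_1,\dots,U_m$, and numbers $\delta>0$ and $M$ with the
following property. Every admissible $\delta$-chain can be cut into at most $M$
consecutive blocks, each of which is a single point or lies in one $U_i$.
\end{lemma}

\begin{proof}
The non-empty compact subsets of $\overline\cD$ form a separable space for the
Hausdorff distance, in which the sets $\{A:A\subset U_\cC\}$ are open. We can
thus extract a sequence $U_1,U_2,\dots$ such that every chain class lies in some
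$U_i$.

We claim that, for some $m$, every periodic admissible $(2/m)$-chain lies in one
of $U_1,\dots,U_m$. Otherwise a subsequence of counterexamples would converge to
a compact set $A$. This set is $F$-invariant and contained in $\Lambda$. Moving
the points of the chains to nearby points of $A$ shows that $A$ lies in one
chain class. Hence $A\subset U_i$ for some $i$, a contradiction.

Let $\delta=1/m$, and partition $\overline\cD$ into $M/2$ sets of diameter at
most $\delta$. Given an admissible $\delta$-chain, let $z_b$ be its last point
in the same set as $z_0$. If $b>0$, then $z_0,\dots,z_{b-1}$ is a periodic
admissible $2\delta$-chain, and it forms one block. The point $z_b$ forms
another. Repeat from $z_{b+1}$. Each set of the partition is used at most once.
\end{proof}

We need two standard facts about~\eqref{sde}. First, the equation generates a
flow of diffeomorphisms $\Phi_{s,t}$ with independent
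increments~\cite[Chapter~4]{Kunita}. The events
\[
\Omega_k=\Bigl\{\sup_{t\le1}\|\Phi_{k,k+t}-\phi_t\|_{C^1(B)}
\le\sigma^{1/2}\Bigr\}
\]
satisfy $\Prob(\Omega_k^c)\le C_q\sigma^q$ for every $q$. Indeed, Gronwall's
inequality bounds all $L^q$ norms of the difference and of its first two
derivatives by $C\sigma$ at each point, and Sobolev's embedding makes the bound
uniform.

Second, the density of $z_1$ is at most $C\sigma^{-2d}$. To see this, divide
space and time by $\sigma^2$. The new equation has uniformly elliptic, bounded
and regular coefficients, so its density at time $1$ is
bounded~\cite[Chapter~1]{Friedman}. This gives the claim at time $\sigma^2$, and
the Chapman--Kolmogorov equation gives it at time $1$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm_pressure}]
Call the claimed bound $\bar p$, and fix $\eta>0$. For each class, apply
Lemma~\ref{lem_volume} with a minimising $\theta$. Then apply
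Lemma~\ref{lem_blocks} to the resulting neighbourhoods. Consider the operators
\[
Ku(z)=\E^z\bigl[\e^{\int_0^1V}1_{\{\tau>1\}}u(z_1)\bigr]\;,\qquad
K_0u(z)=\E^z\bigl[\e^{\int_0^1V}1_{\{\tau>1\}}1_{\Omega_0}u(z_1)\bigr]
\]
on bounded functions. For small $\sigma$, the integral of $V$ over $[k,k+1]$ is
within $\eta$ of $\bar V(z_k)$ on $\Omega_k$. We use the density bound for the
first step, and Lemma~\ref{lem_volume} for the remaining steps, conditionally on
the later increments of the flow. This yields
\[
\|(1_{U_i}K_0)^n\|\le C\sigma^{-2d}\e^{n(\bar p+4\eta)}\;,
\qquad i\le m,\ n\ge1\;.
\]

On $\{\tau>n\}\cap\bigcap_{k<n}\Omega_k$, the sequence $z_0,\dots,z_{n-1}$ is an
admissible $\sigma^{1/2}$-chain. There are at most $(Cn)^M$ ways to choose its
blocks and their labels. Hence
\[
\|K^n\|\le(Cn)^M\sigma^{-2dM}\e^{n(\bar p+4\eta)}
+nC_q\sigma^q\e^{n\|V\|_\infty}\;.
\]
Take $n=\lceil2dML/\eta\rceil$, and then $q$ so large that the second term is
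negligible. Since $\lambda_\sigma(V)\le\frac1n\log\|K^n\|$, we obtain
$\limsup\lambda_\sigma(V)\le\bar p+5\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_limit}]
We have to show that $\min_\Delta p_\cC\le\cP(V)$ for each class. In case (a),
$\int J_j\,\dd\mu=\chi^+(\mu)$ for all ergodic $\mu$. The claim follows
from~\eqref{vp}, by taking for $\theta$ the $j$th vertex of $\Delta$.

In case (b), domination orders the exponents of the different bundles, so that
$\chi^+(\mu)=\max_j\int J_j\,\dd\mu$. Let $\theta^*$ be the given minimiser, and
put $m=-\nabla p_\cC(\theta^*)$. Minimality on $\Delta$ means that
$\sum_j\theta_j^*m_j=\max_jm_j$.

Take ergodic measures $\mu_n$ approaching the supremum in~\eqref{vp} for
$p_\cC(\theta^*)$. Every limit point of the vectors $-(\int J_j\,\dd\mu_n)_j$ is a
subgradient of the convex function $p_\cC$ at $\theta^*$, and thus equals $-m$.
Therefore $\chi^+(\mu_n)-\sum_j\theta_j^*\int J_j\,\dd\mu_n\to0$, which gives
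$p_\cC(\theta^*)\le\cP(V)$.
\end{proof}

\section{Dependence on the noise intensity}
\label{sec_slow}

We now prove Theorem~\ref{thm_slow}. The idea is that rescaling the whole noise
path moves the endpoint in the same way as a perturbation in only $d$
directions. The price is then of order $d$, however long the path is.

Fix $T\ge1$ and a starting point $z$. Since the noise is additive, the solution
is a function of the continuous path $\omega=\sigma W$ on $[0,T]$. Write
$\Phi(\omega)=z_T$, lifted to $\R^d$, and $I(\omega)=\int_0^TV(z_t)\,\dd t$. For
the supremum norm $\|\cdot\|$, these functions are smooth, and their first two
Fr\'echet derivatives are bounded by $\e^{CT}$.

Let $U$ be the principal solution of the linearisation along $z_t$. For $h$ in
the Cameron--Martin space we have $D\Phi\,h=\int_0^TU(T,s)\dot h_s\,\dd s$.
Denote by $\nabla\Phi_i$ the gradients of the components of $\Phi$ in that
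space, so that $\|\nabla\Phi_i\|\le\e^{CT}$. Their Gram matrix
\[
\Sigma=\int_0^TU(T,s)U(T,s)^{\rm T}\,\dd s
\]
satisfies $\Sigma\ge c>0$, and its derivative is bounded by $\e^{CT}$.

We use Gaussian integration by parts in the following
form~\cite[Chapter~5]{Bogachev}. If $u$ is $C^1$, with $u$ and $Du$ of
polynomial growth, then
\begin{equation}
\label{ibp}
\E[Du\,\nabla\Phi_i]
=\E\bigl[u\,(\sigma^{-2}D\Phi_i\,\omega-\Delta\Phi_i)\bigr]\;.
\end{equation}
Here $\Delta\Phi_i(\omega)$ is the mean of
$D^2\Phi_i(\omega)(\widetilde W,\widetilde W)$ over an independent Brownian path
$\widetilde W$. In particular, $|\Delta\Phi_i|\le\e^{CT}$.

\begin{lemma}
\label{lem_liyau}
Let $\psi>0$ be smooth on $\T^d$, and let $G=\psi(\Phi)\e^{I}$. Then
\[
\sigma\frac{\partial}{\partial\sigma}\E[G(\sigma W)]
\ge-\E\bigl[G\,(d+\e^{CT}\|\omega\|)\bigr]\;,
\]
where $C$ does not depend on $\psi$, $z$ or $T$.
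\end{lemma}

\begin{proof}
The left-hand side equals $\E[DG\,\omega]$. Put
\[
b=D\Phi\,\omega\;,\qquad a=\Sigma^{-1}b\;,\qquad v=\sum_ia_i\nabla\Phi_i\;.
\]
Then $|a|+\|v\|\le\e^{CT}\|\omega\|$ and $D\Phi\,v=b$. Hence
\[
DG\,\omega=DG\,v+G\,DI(\omega-v)\;,
\]
and the last term is at least $-G\e^{CT}\|\omega\|$. Applying~\eqref{ibp} to
$u=Ga_i$ and summing over $i$, we get
\[
\E[DG\,v]=\E\Bigl[G\Bigl(\sigma^{-2}a\cdot b-a\cdot\Delta\Phi
-\sum_iDa_i\nabla\Phi_i\Bigr)\Bigr]\;.
\]
Now $a\cdot b\ge0$ and $|a\cdot\Delta\Phi|\le\e^{CT}\|\omega\|$. Furthermore,
\[
Da\,h=\Sigma^{-1}\bigl[D\Phi\,h+D^2\Phi(\omega,h)-(D\Sigma\,h)a\bigr]\;.
\]
The first term contributes $\operatorname{Tr}(\Sigma^{-1}\Sigma)=d$ to
$\sum_iDa_i\nabla\Phi_i$. The other two contribute at most $\e^{CT}\|\omega\|$
in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_slow}]
The eigenvalue $\lambda=\lambda_\sigma(V)$ is simple, and
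$|\lambda|\le\|V\|_\infty$. Let $\psi,\psi^*>0$ be its right and left
eigenfunctions, normalised by $\int\psi\psi^*=1$. All three depend smoothly on
$\sigma$. We differentiate the relation $\E^z[G]=\e^{\lambda T}\psi(z)$ and
integrate against $\psi^*$. The terms containing $\partial_\sigma\psi$ cancel,
and Lemma~\ref{lem_liyau} gives
\begin{equation}
\label{deriv}
T\sigma\frac{\dd\lambda}{\dd\sigma}
\ge-d-\sigma\e^{CT}\E_{\mathbb Q}\|W\|\;,
\qquad\dd\mathbb Q=\e^{-\lambda T}\psi^*(z)\,G\,\dd z\,\dd\Prob\;.
\end{equation}

The measure $\mathbb Q$ is a probability, under which $z_0$ and $z_T$ both have
density $\psi\psi^*$. Its relative entropy with respect to
$\psi\psi^*\dd z\,\dd\Prob$ is therefore
\[
\E_{\mathbb Q}\bigl[\log\psi(z_T)-\log\psi(z_0)+I-\lambda T\bigr]
\le2T\|V\|_\infty\;.
\]
The expectation $\E[\e^{\|W\|^2/4T}]$ is finite and independent of $T$. The
entropy inequality thus yields $\E_{\mathbb Q}\|W\|^2\le CT^2$, and the
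right-hand side of~\eqref{deriv} is at least $-d-\sigma\e^{C'T}$. Choosing
$T=L/C'$, we obtain
\[
\frac{\dd\lambda}{\dd L}=-\sigma\frac{\dd\lambda}{\dd\sigma}
\le\frac{C'(d+1)}L\;.\qedhere
\]
\end{proof}

\section{Sample-path estimates}
\label{sec_sp}

In this section, $\xi_t$ solves~\eqref{sys} with noise $\sigma\,\dd W$ added to
all five real coordinates, and $\tau_0$ is its first-exit time from $\cD_0$. We
take $\kappa\le1$ and $h_0<1/4$, so that $x^2<3$ on $\overline{\cD_0}$. Put
$t_*=\lceil L^4\rceil$.

\begin{prop}
\label{prop_main}
For suitable rational $\kappa$ and $h_0$, there are $p_0>0$ and a continuous
$2\pi$-periodic function $Q$ with range $[-1/\sqrt2,1/\sqrt2]$ such that
\[
\Theta=\sup_{t\le t_*\wedge\tau_0}
\Bigl|\int_0^t\bigl[\re w_s-Q(\log L)\bigr]\dd s\Bigr|
\qquad\text{satisfies}\qquad
\sup_{\xi\in\cD_0}\E^\xi\bigl[\e^{p_0\Theta}\bigr]\le\e^{o(t_*)}\;.
\]
\end{prop}

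The proof occupies the rest of the section. The probability that $|W_t|$ reaches
$L^5$ before time $t_*$ is at most $\e^{-cL^6}$. Since $\Theta\le3t_*$, this
event can be ignored. We therefore stop the process at
\[
\hat t=t_*\wedge\tau_0\wedge\inf\{t:|W_t|\ge L^5\}\;.
\]
Up to that time, the path $\xi_t-\sigma W_t$ is continuously differentiable, is
$\sigma L^5$-close to $\xi_t$, and solves~\eqref{sys} up to an error
$O(\sigma L^5)$ in each equation. Replacing $\xi_t$ by this path changes
$\Theta$ by $o(1)$. \emph{Except in the proof of Lemma~\ref{lem_wait}, all
coordinates below refer to this path.} All error terms are uniform in the
starting point and in the realisation of the noise.

\subsection{Passages near the saddle}

Near $x=y=0$, put $X=x\sqrt{1-x^2/2}$, $u=X+y$ and $v=X-y$. Then $H=-uv/2$ and
$XX'=x-x^3$, where $X'=\dd X/\dd x$. A direct computation gives
\begin{equation}
\label{uv}
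\dot u=m_+u+O(\sigma L^5)\;,\qquad\dot v=-m_-v+O(\sigma L^5)\;,
\end{equation}
with $m_+=X'+yv/2$ and $m_-=X'+yu/2$. Thus $m_\pm=1+O(u^2+v^2)$. Fix $\rho$ so
small that $m_\pm\in[\frac12,2]$ and $X'^2\le2$ for $|u|,|v|\le2\rho$.

A \emph{passage} is a visit to the box $\{|u|,|v|\le\rho\}$. The path enters the
box through $|v|=\rho$ and leaves it through $|u|=\rho$. Outside the box,
$\{H=0\}$ consists of two arcs of regular orbits. We can thus fix $h_0$ so small
that between two passages the path follows one of these arcs, during a time
bounded above and below, and with $\int y^2\,\dd t\ge c$.

By~\eqref{uv}, $|u|$ increases at an exponential rate once
$|u|\ge\sigma L^{12}$. So the part of the $k$th passage on which
$|u|\le\sigma L^{12}$ is an initial interval, possibly empty. We call its length
$\mathsf w_k$ the \emph{waiting time}, and we put $\Gamma=\sum_k\mathsf w_k$. The
rest of the passage lasts at most $3L$.

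Since $\dot H=-y^2H+O(\sigma L^5)$, after $CL$ passages we have
\begin{equation}
\label{smallH}
|H|\le C\sigma L^9\qquad\text{up to time }\hat t\;.
\end{equation}
Every later passage starts with $|u|=2|H|/\rho<\sigma L^{12}$. After the waiting
time,
\[
\frac{\dd}{\dd t}\log|u|=1+O(u^2+v^2)+O(L^{-7})\;,
\]
and $\int(u^2+v^2)\,\dd t=O(1)$ by~\eqref{uv}. Such a passage, if completed
before $\hat t$, therefore lasts $\mathsf w_k+L+O(\log L)$. In particular, there
are at most $3L^3$ passages altogether.

\begin{lemma}
\label{lem_wait}
We have $\E^\xi[\e^{\Gamma/40}]\le\e^{o(t_*)}$, uniformly in $\xi\in\cD_0$.
\end{lemma}

\begin{proof}
The endpoints of a waiting interval are stopping times. Between them, the
diffusion itself satisfies $|u|\le2\sigma L^{12}$ and $|v|\le2\rho$, and
\[
\dd u=[m_+u+O(\sigma^2)]\,\dd t+\sigma(X'\,\dd W^1+\dd W^2)\;.
\]
Let $a=1+X'^2\in[1,3]$ and $\psi(u)=(u^2+18\sigma^2)^{-1/2}$. By It\^o's
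formula, the drift of $\psi(u)$, divided by $\psi(u)$, is
\begin{align*}
&-\frac{m_+u^2+a\sigma^2/2}{u^2+18\sigma^2}
+\frac{3a\sigma^2u^2/2}{(u^2+18\sigma^2)^2}+O(\sigma)\\
&\qquad\le-\frac{u^2/4+\sigma^2/2}{u^2+18\sigma^2}+O(\sigma)\le-\frac1{40}\;.
\end{align*}
So $\e^{t/40}\psi(u_t)$ is a supermartingale on this interval. The conditional
expectation of $\e^{\mathsf w_k/40}$, given the past, is at most
$\sup\psi/\inf\psi\le CL^{12}$. Hence
$\E[\e^{\Gamma/40}]\le(CL^{12})^{3L^3}$.
\end{proof}

Once~\eqref{smallH} holds, $y$ vanishes exactly once between the $k$th passage
and the next, at a time $t_k$ when $x=\pm\sqrt2+o(1)$. We call
$[t_k,t_{k+1}]\subset[0,\hat t\,]$ a \emph{loop}, and we put $T_k=t_{k+1}-t_k$.
The homoclinic solution is $x=\pm\sqrt2/\cosh t$. With $s(t)=2/\cosh^2t$, the
above estimates and continuous dependence on the data give
\begin{align}
\label{F1}
T_k&=L+\mathsf w_{k+1}+O(\log L)\;,\\
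\label{F2}
x^2(t_k+t)&\le C(\e^{-t}+\e^{-(T_k-t)})+\sigma
&&\text{for }0\le t\le T_k\;,\\
\label{F3}
x^2(t_k+t)&=s(t)+o(1)&&\text{locally uniformly in }t\;.
\end{align}
From now on we discard the first and the last loop. For any $t\le\hat t$, the
remaining loops contained in $[0,t]$ cover this interval up to a set of length
at most $CL^2+\Gamma$.

\subsection{The timer $r$}

Let $R$ be the solution of $\dot R=\kappa s-R^3$ with $R(-\infty)=0$. It
satisfies $0<R(t)\le\kappa\int_{-\infty}^ts$. The equation
\[
\frac{\dd}{\dd t}R^{-2}=2-2\kappa sR^{-3}
\]
shows first that $R^{-2}\le2t+C$ for $t\ge0$, and then that $R^{-2}=2t+O(1)$ as
$t\to\infty$. Hence
\[
\varphi(t):=\int_{-\infty}^t2R^2=\log t+\varphi_\infty+O(1/t)
\]
for a constant $\varphi_\infty$. Moreover, $\varphi\to0$ locally uniformly as
$\kappa\to0$.

\begin{lemma}
\label{lem_timer}
We have $r(t_k+t)=R(t)+o(1)$ locally uniformly in $t$. For every large fixed $A$,
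\[
\int_{t_k+A}^{t_k+t}2r^2=\log(t/A)+O(1/A)+o(1)
\qquad\text{for }A\le t\le T_k-A\;.
\]
\end{lemma}

\begin{proof}
Measure time from $t_k$, and write $T=T_k\in[L/2,t_*]$. By~\eqref{F2},
$\dot r=-r^3+e(t)$ with
\[
|e(t)|\le C(\e^{-t}+\e^{-(T-t)})+\sigma^{1/2}\;.
\]
The unforced equation does not expand distances, and after a time $t$ its
solutions are bounded by $(2t)^{-1/2}$. Comparing with it from time $T/4$ on, we
get
\begin{equation}
\label{rsmall}
|r(t)|\le CL^{-1/2}+C\e^{-(T-t)}\qquad\text{for }T/2\le t\le T\;.
\end{equation}
Applied to the preceding loop, this gives $|r-R|\le C\e^{-A'}+o(1)$ at time
$-A'$, for any fixed $A'$. Non-expansion and~\eqref{F3} then imply the first
claim.

In particular, $r(A)>0$, and $q=r^{-2}$ satisfies $q(A)=2A+O(1)$. We have
$\dot q=2-2q^{3/2}e$. As long as $q\le3t$ and $t\le T-20\log L$, the integral of
$q^{3/2}|e|$ from $A$ to $t$ is at most $1$, for large $A$ and small $\sigma$. A
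continuity argument thus yields $q=2t+O(1)$ on $[A,T-20\log L]$, that is,
$2r^2=1/t+O(1/t^2)$. On the remaining interval $[T-20\log L,T-A]$, the integral
of $r^2$ is $O(\e^{-2A})+o(1)$ by~\eqref{rsmall}, and $\log t$ varies by $o(1)$.
\end{proof}

\subsection{The oscillator $w$}

We begin with an elementary observation. Suppose that
$\dot{\hat w}=\kappa(1-|\hat w|^2)\hat w+e(t)$ on an interval starting at $t_0$,
with $\int|e|\le\eps\le0.1$ and $|\hat w(t_0)|\in[0.9,1.1]$. In polar
coordinates one sees that $|\hat w|$ stays in $[0.8,1.2]$, and that
\begin{equation}
\label{polar}
\begin{aligned}
|\arg\hat w(t)-\arg\hat w(t_0)|&\le2\eps\;,\\
\bigl||\hat w(t)|-1\bigr|
&\le\e^{-\kappa(t-t_0)}\bigl||\hat w(t_0)|-1\bigr|+\eps\;.
\end{aligned}
\end{equation}

Now replace $(x^2,r)$ by $(s,R)$ in the equation for $w$, and write
$w=\e^{\ii\varphi}\hat w$. This gives the limiting equation
\begin{equation}
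\label{limeq}
\dot{\hat w}=\kappa(1-|\hat w|^2)\hat w+s(t)(\e^{-\ii\varphi(t)}-\hat w)\;,
\end{equation}
for which the disc $\{|\hat w|\le3\}$ is positively invariant.

\begin{lemma}
\label{lem_scatter}
For sufficiently small $\kappa>0$ the following holds.
\begin{enumerate}
\item[\rm(i)] Solutions of~\eqref{limeq} with $|\hat w(-A)|\le3$, for large $A$,
converge as $t\to\infty$, uniformly in $A$ and in the initial value. The limit
$G_A(\hat w(-A))$ lies on the unit circle $S^1$, within distance $0.2$ of $1$.
\item[\rm(ii)] The map $G_A$ is $\frac12$-Lipschitz on
$\{0.9\le|\hat w|\le1.1\}$.
\item[\rm(iii)] As $A\to\infty$, $G_A$ converges uniformly on $S^1$ to a map
$G:S^1\to S^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\int_\R s=4$. Fix $A_0$ with $4\int_{A_0}^\infty s\le0.01$, and let
$A\ge A_0$. For $\kappa=0$ and $\varphi=0$ the equation is linear, and
$|\hat w(A_0)-1|\le4\e^{-3.99}<0.08$. For small $\kappa$ we therefore have
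$|\hat w(A_0)-1|\le0.09$. Since the forcing term is bounded by $4s$, claim (i)
follows from~\eqref{polar}.

For two solutions, the identity
\[
2\re\bigl[\overline{(w_1-w_2)}(|w_1|^2w_1-|w_2|^2w_2)\bigr]
=(|w_1|^2+|w_2|^2)|w_1-w_2|^2+(|w_1|^2-|w_2|^2)^2
\]
yields
\[
\frac{\dd}{\dd t}\log|\hat w_1-\hat w_2|
\le\frac\kappa2\sum_{j=1,2}(1-|\hat w_j|^2)-s\;.
\]
On $[-A,-A_0]$ and on $[A_0,\infty)$ we have $|\hat w_j|\in[0.8,1.2]$, and
$\kappa(1-|\hat w_j|^2)$ differs from $\frac{\dd}{\dd t}\log|\hat w_j|$ by at
most $5s$. Each of these two intervals thus contributes less than $0.5$ to the
integral of the first term. The interval $[-A_0,A_0]$ contributes at most
$2\kappa A_0\le0.1$. So the distance is multiplied by at most
$\e^{1.1-3.9}<\frac12$, which proves (ii).

Finally, let $A'>A$. By~\eqref{polar}, a solution starting from $\omega\in S^1$
at time $-A'$ is within $O(\e^{-A})$ of $\omega$ at time $-A$. Together with
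(ii), this proves (iii).
\end{proof}

We fix such a rational $\kappa$. For $\vartheta\in\R$, let
$\omega_*(\vartheta)$ be the fixed point of the contraction
$\omega\mapsto\e^{\ii\varphi_\infty}G(\e^{\ii\vartheta}\omega)$ of $S^1$, and
define
\begin{equation}
\label{defQ}
Q(\vartheta)=\re\frac{\omega_*(\vartheta)\,\e^{\ii\vartheta}}{1+\ii}\;.
\end{equation}
The function $\omega_*$ is continuous and $2\pi$-periodic, and it stays within
$0.2$ of $\e^{\ii\varphi_\infty}$. Hence
$\omega_*(\vartheta)\e^{\ii\vartheta}$ winds once around $S^1$ in each period,
and $Q$ has range $[-1/\sqrt2,1/\sqrt2]$.

\begin{proof}[Proof of Proposition~\ref{prop_main}]
Fix a large $A$. We write $\eps$ for any error that tends to $0$ when first
$\sigma\to0$ and then $A\to\infty$.

By~\eqref{F3} and Lemma~\ref{lem_timer}, we have
$w(t_k+t)=\e^{\ii\varphi(t)}\hat w(t)+o(1)$ for $|t|\le A$. Here $\hat w$
solves~\eqref{limeq} with $\hat w(-A)=\e^{-\ii\varphi(-A)}w(t_k-A)$. Put
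$\omega_k=\e^{\ii\varphi_\infty}\hat w(\infty)\in S^1$. Then
$w(t_k+A)=\omega_kA^{\ii}+O(\eps)$.

On $[t_k+A,t_{k+1}-A]$, apply~\eqref{polar} to $w\exp\{-\ii\int2r^2\}$.
By~\eqref{F2}, the forcing term has integral $O(\eps)$. Using
Lemma~\ref{lem_timer}, we find
\begin{equation}
\label{wloop}
w(t_k+t)=\omega_kt^{\ii}+O(\eps)\qquad\text{for }A\le t\le T_k-A\;.
\end{equation}
Taking $t=T_k-A$ and applying Lemma~\ref{lem_scatter} gives the recursion
\[
\omega_{k+1}=\e^{\ii\varphi_\infty}G(T_k^{\ii}\omega_k)+O(\eps)\;.
\]

Write $\omega_*=\omega_*(\log L)$. Since $T_k\ge L/2$, we have
$|T_k^{\ii}-L^{\ii}|\le2|T_k-L|/L$, and thus
\[
|\omega_{k+1}-\omega_*|
\le\frac12|\omega_k-\omega_*|+\frac{|T_k-L|}L+O(\eps)\;.
\]
There are at most $3L^3$ loops, so that
\[
L\sum_k|\omega_k-\omega_*|\le4L+2\sum_k|T_k-L|+O(\eps t_*)\;.
\]
Integrating~\eqref{wloop} and using
$\int_0^Tt^{\ii}\,\dd t=T^{1+\ii}/(1+\ii)$, we also get
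\[
\Bigl|\int_{t_k}^{t_{k+1}}\Bigl(w-\frac{\omega_*L^{\ii}}{1+\ii}\Bigr)\dd t\Bigr|
\le L|\omega_k-\omega_*|+C|T_k-L|+O(\eps T_k)\;.
\]
By~\eqref{F1}, $\sum_k|T_k-L|\le\Gamma+O(L^3\log L)$. We sum over the loops, and
bound the integrand by a constant on the time they do not cover. This yields
\[
\Theta\le C_1\Gamma+O(\eps t_*)\;,
\]
where $C_1$ does not depend on $A$. Since $A$ is arbitrarily large,
Lemma~\ref{lem_wait} proves the proposition with $p_0=1/(40C_1)$.
\end{proof}

\section{Escape rates and exit times}
\label{sec_exit}

We abbreviate $Q=Q(\log L)$. By Proposition~\ref{prop_main} and the Markov
property, there are numbers $\eta_\sigma\to0$ such that
\begin{equation}
\label{mgf}
\E^\xi\Bigl[\e^{p\int_s^t(\re w-Q)}1_{\{\tau_0>t\}}\Bigr]
\le\e^{\eta_\sigma(t-s+t_*)}
\end{equation}
for all $|p|\le p_0$, $0\le s\le t$ and $\xi\in\cD_0$.

Along deterministic orbits in $\overline{\cD_0}$, each of the quantities $|H|$,
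$(|r|-3^{1/3})_+$ and $(|w|-1)_+$ is non-increasing, and it decreases strictly
over any time interval unless it vanishes. For $H$, this is because $y$ vanishes
on an interval only at an equilibrium. Hence $\cK$ is positively invariant, and
the time-one map sends it into its interior. Gronwall's inequality and the
Gaussian tail of $\sup_{t\le1}|W_t|$ give
\begin{equation}
\label{trap}
\Prob^\xi\{\tau_0\le n\text{ or }\xi_n\notin\cK\}\le n\e^{-c/\sigma^2}
\qquad\text{for }\xi\in\cK,\ n\in\mathbb N\;.
\end{equation}

\subsection{Proof of Theorem~\ref{thm_cycling}}

Each of the three quantities above attains its maximum on the compact invariant
set $\Lambda$. Looking backwards in time shows that these maxima are zero.
Clearly $\zeta=0$ on $\Lambda$ as well, so $\Lambda\subset\cD$.

Let $\lambda^0_\sigma$ denote the quantity~\eqref{lambda} for the process $\xi_t$
in $\cD_0$. We claim that
\begin{equation}
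\label{lambda0}
\lambda_\sigma^0(p\re w)=pQ+o(1)\qquad\text{for }|p|\le p_0\;.
\end{equation}
The upper bound is~\eqref{mgf}. For the lower bound, fix $\eta>0$ and start in
$\cK$. By Proposition~\ref{prop_main}, Markov's inequality and~\eqref{trap}, the
event $\{\Theta\le\eta t_*,\ \tau_0>t_*,\ \xi_{t_*}\in\cK\}$ has probability at
least $\frac12$ for small $\sigma$. Iterating gives
$\lambda_\sigma^0(p\re w)\ge pQ-|p|\eta-(\log2)/t_*$.

Now take a rational $\nu\le p_0$, and put $a=\nu(3+\re w)$, which lies in
$[\nu,5\nu]$ up to time $\tau_0$. Let $A_t=\int_0^ta$. Conditionally on a path of
$\xi$ with $\tau_0>t\ge1$, the variable $\zeta_t$ is Gaussian, with mean
$\e^{A_t}\zeta_0$ and variance between $c\sigma^2\e^{2A_t}$ and
$C\sigma^2\e^{2A_t}$. The conditional probability that $|\zeta_t|<1$ is thus at
most $C\sigma^{-1}\e^{-A_t}$. Hence $\lambda_\sigma(0)\le\lambda_\sigma^0(-a)$.

Conversely, let $|\zeta_0|\le\sigma$ and fix $T\ge1$. The conditional probability
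that $|\zeta_T|\le\sigma$ is at least $c\e^{-A_T}$, with $c$ independent of $T$.
The conditional probability that $|\zeta|$ reaches $1$ before time $T$ tends to
$0$ uniformly. For small $\sigma$, the conditional probability of survival up to
time $nT$ is therefore at least $(c/2)^n\e^{-A_{nT}}$. This gives
$\lambda_\sigma(0)\ge\lambda_\sigma^0(-a)-C/T$.

Since $T$ is arbitrary, \eqref{lambda0} yields
$\lambda_\sigma(0)=-\nu(3+Q)+o(1)$. \qed

\begin{remark}[The example on a torus]
\label{rem_torus}
Embed $\overline{\cD_0}$ in a large flat torus and extend the vector field
smoothly. Let $\cK'\subset\cD_0$ be a slightly larger set of the same form as
$\cK$, so that it also satisfies~\eqref{trap}. Fix $0<p\le p_0\wedge\frac12$.
Choose a smooth $V$ with $V=p\re w$ near $\cK$, $V\le p\re w$ on $\cD_0$, and
$V=-1$ outside $\cK'$.

The lower bound in~\eqref{lambda0} carries over, since its proof can be confined
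to any neighbourhood of $\cK$. For the upper bound, consider the interval
$[0,t_*]$. Until the process hits $\cK'$ we have $V\le pQ$. Afterwards it stays
in $\cD_0$, except with probability $t_*\e^{-c/\sigma^2}$, and
Proposition~\ref{prop_main} applies. Thus $\lambda_\sigma(V)=pQ(\log L)+o(1)$ in
the setting of Theorem~\ref{thm_slow}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm_arrhenius}}

The noise spans all directions except $\partial_Y$. If $f$ denotes the drift,
then $[\partial_{\re w},[\partial_Z,[\partial_Z,f]]]=2\partial_Y$. This is the
bracket condition. The process $Z$ is an Ornstein--Uhlenbeck process independent
of $\xi$.

\begin{lemma}
\label{lem_OU}
Let $q$ be a deterministic continuous function on $[s,t]$, with
$|q|\le b\le\frac12$. Then
\[
\E\Bigl[\exp\Bigl\{\frac1{\sigma^2}\int_s^tqZ^2\Bigr\}\Bigr]
\le3\exp\Bigl\{\frac12\int_s^tq+b^2(t-s)\Bigr\}\;.
\]
\end{lemma}

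\begin{proof}
Let $h$ solve $\dot h=2h-q-2b^2$ with $h(t)=0$. Then $|h|\le b$ and
$\int_s^th=\frac12\int_s^t(q+2b^2)-\frac12h(s)$. It\^o's formula for $hZ^2$ gives
\[
\frac1{\sigma^2}\int_s^t(q+2b^2)Z^2=\frac{h(s)Z_s^2}{\sigma^2}+\int_s^th+M\;,
\qquad M=\frac2\sigma\int_s^thZ\,\dd W\;.
\]
Since $\frac12\langle M\rangle\le2b^2\sigma^{-2}\int_s^tZ^2$, it follows that
\[
\frac1{\sigma^2}\int_s^tqZ^2
\le\frac{bZ_s^2}{\sigma^2}+\int_s^th+M-\frac12\langle M\rangle\;.
\]
The exponential of $M-\frac12\langle M\rangle$ has conditional expectation at
most $1$ given the past at time $s$. The variable $Z_s$ is centred Gaussian with
variance at most $\sigma^2/2$, so $\E[\e^{bZ_s^2/\sigma^2}]\le\sqrt2$.
\end{proof}

Fix $p=p_0\wedge\frac1{200}$. We apply the lemma conditionally on $\xi$, on the
event $\{\tau_0>t\}$, with $b=3p$. Note that $b^2<p/20$.

Assume first that $Q\ge\frac12$. Before time $\tau$ we have $Y<0$, and thus
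$\dot Y\ge Z^2\re w$. So $\tau>t$ implies $\int_0^tZ^2\re w\le1$. Markov's
inequality, Lemma~\ref{lem_OU} with $q=-p\re w$, and~\eqref{mgf} give
\[
\Prob\{\tau>t\}\le3\exp\Bigl\{\frac p{\sigma^2}
-\Bigl(\frac p4-\frac p{20}-\eta_\sigma\Bigr)t+\eta_\sigma t_*\Bigr\}\;.
\]
Integrating the minimum of this bound and $1$ over $t$ yields
$\E[\tau]\le C\sigma^{-2}$.

Assume now that $Q\le-\frac12$, and let $n=\lceil\e^{c_0/\sigma^2}\rceil$.
By~\eqref{trap} and the analogous bound for $Z$, we have $\tau_0>n$ and
$\sup_{[0,n]}|Z|\le\frac1{10}$, except with probability $2n\e^{-c/\sigma^2}$. In
that case $Y$ stays above $-2$, so $\tau\le n$ requires $Y$ to cross
$[-\frac14,0]$ upwards. During the crossing, $\dot Y\le Z^2(\re w+\frac14)$, and
the right-hand side is at most $0.0225$ in absolute value. Rounding the
endpoints of the crossing, we find integers $0\le s<t\le n$ such that
\[
\int_s^tZ^2\bigl(\re w+\tfrac14\bigr)\ge\tfrac15\;.
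\]
By Lemma~\ref{lem_OU} with $q=p(\re w+\frac14)$ and by~\eqref{mgf}, the
probability that this happens for a given pair $(s,t)$, with $\tau_0>t$, is at
most
\[
3\exp\Bigl\{-\frac p{5\sigma^2}
-\Bigl(\frac p8-\frac p{20}-\eta_\sigma\Bigr)(t-s)+\eta_\sigma t_*\Bigr\}
\le\e^{-p/(6\sigma^2)}\;.
\]
Therefore
$\Prob\{\tau\le n\}\le2n\e^{-c/\sigma^2}+n^2\e^{-p/(6\sigma^2)}$, which is at
most $\e^{-c_0/\sigma^2}$ if $c_0$ is small enough.

Since $Q$ is periodic with range $[-1/\sqrt2,1/\sqrt2]$, both cases occur for
arbitrarily small $\sigma$. Hence $\sigma^2\log\E[\tau]$ has no limit. \qed

\end{document}
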